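\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title[Chernoff's theorem and Alexandrov spaces]{Failure of Chernoff's theorem and of strong unique continuation on Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Chernoff, a nonzero function on $\R^n$ whose iterated Laplacians satisfy Carleman's condition cannot vanish to infinite order at a point. The same is known on rank one Riemannian symmetric spaces. We show that a lower bound on the sectional curvature does not suffice for such a theorem. In every dimension $n\geq 5$ there is a compact Alexandrov space of nonnegative curvature on which an eigenfunction of the Laplacian vanishes to infinite order at a point. Thus strong unique continuation fails on Alexandrov spaces and on noncollapsed Ricci limit spaces. The space is the double of a bounded convex $C^1$ domain in $\R^n$ which has a Neumann eigenfunction vanishing to infinite order at a boundary point.
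\end{abstract}

\maketitle

\section{Introduction and the main results}

A class of smooth functions is quasi-analytic if none of its nonzero members vanishes to infinite order at a point. On an interval, the Denjoy--Carleman theorem tells us which bounds on the successive derivatives define such a class. In several variables one may hope to bound only the powers of the Laplacian. This was first done by Bochner, and in 1975 Chernoff obtained the following form of the result.

\begin{thm}[Chernoff \cite{C}]\label{chernoff}
Suppose that $f\in C^\infty(\R^n)$, that $\Delta^m f\in L^2(\R^n)$ for every $m\geq0$, and that
\begin{equation}\label{carleman}
\sum_{m=1}^\infty\|\Delta^m f\|_2^{-\frac1{2m}}=\infty .
\end{equation}
If $f$ vanishes to infinite order at one point, then $f=0$.
\end{thm}

Ganguly, Manna and Thangavelu \cite{GMT} carried this theorem over to the rank one symmetric spaces of compact and noncompact type. A version for functions vanishing on an open set had been proved by Bhowmik, Pusti and Ray \cite{BPR} on noncompact symmetric spaces of any rank. Recently Bhowmik and Pradhan \cite{BP} obtained an analogue on compact quasi-analytic manifolds. The proofs use either the symmetry or the high regularity of the space.

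The statement itself needs much less. It makes sense on any metric measure space with a Laplacian, if we say that $f$ vanishes to infinite order at $o$ when
$$|f(x)|\leq C_m\, d(x,o)^m\qquad\text{for every } m\geq 0$$
and all $x$ near $o$. Euclidean spaces and symmetric spaces of compact type have nonnegative sectional curvature, and it is natural to ask whether this alone is enough. The setting for the question is the class of Alexandrov spaces. It contains the Gromov--Hausdorff limits of manifolds of a given dimension with a common lower bound on the sectional curvature. Each such space has a canonical Laplacian, associated with the form $\int|\nabla f|^2$ and the Hausdorff measure \cite{KMS}.

Every eigenfunction satisfies \eqref{carleman}. So the question contains the problem of strong unique continuation on Alexandrov spaces, which to our knowledge has remained open; see \cite{DZ1}. Our main result answers both in the negative.

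\begin{thm}\label{alex}
For every $n\geq5$ there is a compact $n$-dimensional Alexandrov space $X$ of nonnegative curvature with the following properties.
\begin{enumerate}
\item $X$ is homeomorphic to $\Sp^n$, all its tangent cones are Euclidean, and it is a noncollapsed limit of smooth closed manifolds of positive sectional curvature.
\item Some nonzero eigenfunction $f$ of the Laplacian on $X$ vanishes to infinite order at a point. In particular, Chernoff's theorem fails on $X$.
\item Some nonzero harmonic function on $X\times\R$ vanishes to infinite order at a point.
\end{enumerate}
\end{thm}

On a smooth manifold eigenfunctions vanish to finite order, by Aronszajn's theorem \cite{A}. Donnelly and Fefferman \cite{DF} bounded the order in terms of the eigenvalue, with constants that involve two-sided curvature bounds. Theorem \ref{alex} shows that even on smooth manifolds a polynomial estimate cannot rest on a lower curvature bound alone.

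\begin{cor}\label{smooth}
Let $n\geq5$. There are $\Lambda>0$ and smooth closed $n$-manifolds $M_i$ of positive sectional curvature, with diameters bounded above and volumes bounded away from zero, such that no estimate
$$\|f\|_{L^2(B(x,r))}\geq c\,r^N\|f\|_{L^2(M_i)},\qquad x\in M_i,\quad 0<r<1,$$
with $c,N>0$ independent of $i$, holds for all linear combinations $f$ of eigenfunctions on $M_i$ with eigenvalues at most $\Lambda$.
\end{cor}

The closest earlier result concerns the larger class of $\mathrm{RCD}(K,N)$ spaces, in which only a weighted Ricci curvature is bounded below.

\begin{thm}[Deng--Zhao \cite{DZ1,DZ2}]
Strong unique continuation fails for harmonic functions on some $\mathrm{RCD}(K,N)$ space for every $K\in\R$ and $N\geq4$, and for eigenfunctions on some $\mathrm{RCD}(K,4)$ space.
\end{thm}

In these examples the vanishing takes place at the tip of a metric horn, and it is caused by the collapse of the cross-sections. Such a point cannot occur in an Alexandrov space. We know of no earlier example on any noncollapsed space.

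Our space is the double of a convex domain, and Theorem \ref{alex} follows from a statement about the ordinary Laplacian.

\begin{thm}\label{convex}
Let $n\geq5$. There is a bounded convex domain $D\subset\R^n$, whose boundary is $C^1$ everywhere and $C^\infty$ away from one point $o$, and a nonzero Neumann eigenfunction $u$ of $D$ such that
$$|u(x)|\leq C_m|x-o|^m\qquad\text{for all } x\in D \text{ and all } m\geq0 .$$
\end{thm}

This should be compared with two positive results for harmonic functions. With the Dirichlet condition, convexity does prevent vanishing to infinite order at the boundary \cite{AEK}. With the Neumann condition the same conclusion holds in $C^{1,1}$ domains \cite{AE}.

We describe the idea of the proof. Near $o$ the domain $D$ looks, at smaller and smaller scales, like a sequence of cones. Convexity forces the cross-sections of these cones to increase, so their total variation is finite. We must nevertheless drive the frequency of $u$ to infinity. This is possible because a Neumann eigenvalue can rise quickly when the domain grows. A whispering gallery mode with eigenvalue about $k^2$ lives within distance $k^{-2/3}$ of the boundary. If we add a corrugated layer of thickness $k^{-2}$, which convexity permits, the eigenvalue rises by about $k^{2/3}$. For a suitable cross-section the gaps between these eigenvalues are only $O(k^{1/2})$. We can therefore pass to another mode, fill in the corrugation, and begin again at a higher level. Doubling the eigenvalue costs a layer of thickness $O(k^{-2/3})$, and these costs are summable.

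Passing from one mode to another is the device of Pli\'s \cite{P}. Cones with a varying cross-section are familiar from the work of Colding and Naber \cite{CN}. The bound on the gaps is an analogue of an observation of Bambah and Chowla \cite{BC} on sums of two squares.

\begin{rem}
We do not know whether Theorems \ref{alex} and \ref{convex} hold for $n=3,4$. Our eigenfunction does not vanish on any open set, so the problem of weak unique continuation on Alexandrov spaces is not settled here.
\end{rem}

The paper is organised as follows. Section 2 collects what we need about convex cones and the Neumann problem. In Section 3 we construct the increasing sequence of cross-sections. In Section 4 we join the corresponding cones and prove the results stated above.

\section{Preliminaries on convex cones and the Neumann problem}

Throughout, $n\geq5$, and functions are real unless we say otherwise. A Neumann solution of $(\Delta+\lambda)u=0$ in a Lipschitz domain is a weak solution with the natural boundary condition. We use three standard facts freely.

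First, such a solution is smooth up to the smooth parts of the boundary. Second, it satisfies the local bounds and H\"older estimates of De Giorgi, Nash and Moser up to the whole boundary, with constants that are uniform under uniformly bi-Lipschitz changes of variables. Third, it is zero if it vanishes on an open piece of smooth boundary. Indeed, its extension by zero across that piece is then a weak solution, and hence real analytic. The same facts hold for domains in the sphere.

A smooth boundary point is called \emph{strictly convex} if the second fundamental form is positive definite there.

\subsection{Caps and cones}
We write $x=(x',x_n)\in\R^{n-1}\times\R$, and use the polar coordinates $\omega=(\xi\sin t,\cos t)$, $\xi\in\Sp^{n-2}$, on $\Sp^{n-1}$. For a smooth function $\psi:\Sp^{n-2}\to(\pi/3,\pi/2)$ let
$$\Omega(\psi)=\{t<\psi(\xi)\}.$$
We call $\Omega=\Omega(\psi)$ a \emph{cap} if all its boundary points are strictly convex. This is so for constant $\psi$, and it is preserved by small changes of $\psi$ in $C^2$. The cone over a cap is
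$$C(\Omega)=\{x_n>N(x')\},\qquad N(x')=|x'|\cot\psi(x'/|x'|).$$
The function $N$ is convex. At $x'\neq0$ the kernel of its Hessian is the radial direction.

Given a Neumann eigenvalue $\mu$ of $\Omega$, we define its \emph{exponent} $\alpha\geq0$ by $\alpha(\alpha+n-2)=\mu$. Let $u\neq0$ be a Neumann solution of $(\Delta+\lambda)u=0$ near the vertex of $C(\Omega)$. Separation of variables gives
\begin{equation}\label{expansion}
u(r\omega)=\sum_\mu r^{\alpha}j_\alpha(r)\phi_\mu(\omega).
\end{equation}
Here $\phi_\mu$ lies in the eigenspace of $\mu$, and $j_\alpha(r)$ is the Bessel function of order $\alpha+\frac n2-1$ at $\sqrt\lambda\,r$, divided by the first term of its power series. Thus $j_\alpha(r)\to1$ as $r\to0$, uniformly in $\alpha$.

We call the first nonzero $\phi_\mu$ the \emph{leading term} of $u$. If it is $\phi$, with exponent $\alpha$, then for small $r_1$
\begin{equation}\label{decay}
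\|u(r\,\cdot)\|_{L^2(\Omega)}\leq2(r/r_1)^\alpha\|u(r_1\cdot)\|_{L^2(\Omega)},\qquad 0<r\leq r_1 .
\end{equation}
By \eqref{expansion} and Caccioppoli's inequality we also have, in $H^1$ on bounded sets,
\begin{equation}\label{blowup}
\eps^{-\alpha}u(\eps r\omega)\longrightarrow r^\alpha\phi(\omega)\qquad(\eps\to0).
\end{equation}

Similarly, a Neumann harmonic function on $C(\Omega)\cap\{|x|>R\}$ which belongs to $L^{2n/(n-2)}$ has the form $\sum_\mu r^{2-n-\alpha}\phi_\mu(\omega)$. As $r\to\infty$, the first nonzero term gives the leading behaviour of the function and of its gradient, uniformly up to the boundary.

\subsection{Variation of the domain}
Let $\Xi$ be a bi-Lipschitz map defined on a domain $D\subset\R^n$. Put
$$a_\Xi(v,w)=\int_{\Xi(D)}(\nabla\tilde v\cdot\nabla\tilde w-\lambda\tilde v\tilde w)\,dx,\qquad \tilde v=v\circ\Xi^{-1},\quad \tilde w=w\circ\Xi^{-1}.$$
Let $Y$ be a smooth compactly supported vector field. Suppose that near its support $\partial D$ is smooth and $v,w$ are Neumann solutions. Then we have Hadamard's formula
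\begin{equation}\label{hadamard}
\frac d{ds}\Big|_{s=0}a_{\id+sY}(v,w)=\int_{\partial D}(Y\cdot\nu)\,(\nabla v\cdot\nabla w-\lambda vw),
\end{equation}
where $\nu$ is the outer normal. Indeed, the other two terms in the derivative are $-a_{\id}(Y\cdot\nabla v,w)$ and $-a_{\id}(v,Y\cdot\nabla w)$, and both vanish.

The next lemma will show that boundary variations give us enough freedom.

\begin{lem}\label{flow}
Let $u\neq0$ and $z$ be Neumann eigenfunctions of a bounded convex domain in $\R^n$, or of a cap, possibly with different eigenvalues. Let $\Gamma$ be a relatively open smooth part of the boundary. Suppose that the maximum of $|u|$ over the boundary is attained only in $\Gamma$, and that
$$\nabla u\cdot\nabla z=c\,uz\quad\text{on }\Gamma$$
for some constant $c>0$. Then $z=0$.
\end{lem}

\begin{proof}
The maximum is positive. For $b$ slightly smaller than it, the set $K$ of boundary points where $|u|\geq b$ is a compact subset of $\Gamma$ with nonempty interior. The field $u\nabla u$ is tangent to $\Gamma$, and its forward flow preserves $K$. Along this flow $\dot z=cu^2z$. As $z$ is bounded, it vanishes on $K$, and hence everywhere.
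\end{proof}

\subsection{Symmetry types}
A \emph{type} $\delta$ consists of a compact group $G\subset O(n-1)$, acting on $x'$, and a nontrivial irreducible real representation of $G$. A domain is $\delta$-symmetric if it is $G$-invariant. A function on it is of type $\delta$ if it lies in the corresponding isotypic component. A continuous function of type $\delta$ vanishes on the axis $x'=0$.

For a $\delta$-symmetric cap $\Omega$ we write $\mu(\Omega,\delta)$ for the lowest Neumann eigenvalue among functions of type $\delta$.

\section{Neumann eigenvalues of increasing caps}

The aim of this section is the following result. It allows the level to fall at each change of type, and still makes it tend to infinity.

\begin{prop}\label{chain}
There are caps $\Omega_0\Subset\Omega_1\Subset\cdots$ exhausting the open hemisphere, and types $\delta_0,\delta_1,\dots$, such that
\begin{enumerate}
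\item $\Omega_j$ and $\Omega_{j+1}$ are both $\delta_j$-symmetric;
\item $\mu(\Omega_{j+1},\delta_{j+1})<\mu(\Omega_{j+1},\delta_j)$;
\item $\mu(\Omega_j,\delta_j)\to\infty$.
\end{enumerate}
\end{prop}

\subsection{Caps invariant under a torus}
Write $\xi=(\xi_1,\xi_2,\xi_3)\in\C\times\C\times\R^{n-5}$. The torus $\T^2$ acts by translating the arguments $\theta=(\theta_1,\theta_2)$ of $\xi_1$ and $\xi_2$. Fix $\beta\in(\pi/3,\pi/2)$, and put
$$\psi_0=\beta-\eta\,(|\xi_1|^2-|\xi_2|^2)^2,\qquad \Omega^\sigma=\Omega(\psi_0+\sigma),\quad 0\leq\sigma\leq\sigma_0 .$$
The positive numbers $\eta,\sigma_0$, and a number $c_0$ introduced below, are fixed so small that every function $\psi$ that occurs defines a cap and has $|\nabla\psi|\leq1$. Positive constants $c,C$ may depend on $n,\beta,\eta,\sigma_0,c_0$ and on nothing else. The word ``large'' is used in the same sense.

For a \emph{weight} $A=(a,b)\in\Z^2$ put $|A|=|a|+|b|$ and
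$$W_A=|\nabla(A\cdot\theta)|^2=\frac1{\sin^2t}\Big(\frac{a^2}{|\xi_1|^2}+\frac{b^2}{|\xi_2|^2}\Big)\geq|A|^2 .$$
The inequality is that of Cauchy--Schwarz. The lowest Neumann eigenvalue of $\Omega^\sigma$ on the functions $Fe^{iA\cdot\theta}$, with $F$ invariant under $\T^2$, is
$$\mu_A(\sigma)=\min\Big\{\int_{\Omega^\sigma}|\nabla F|^2+W_AF^2\ :\ F\text{ invariant},\ \int_{\Omega^\sigma}F^2=1\Big\}.$$
It does not depend on the signs of $a$ and $b$.

We call $A$ \emph{balanced} if $|a|,|b|\geq|A|/3$. Let $V_A$ be the minimum of $W_A$ on $\overline{\Omega^\sigma}$. If $A$ is balanced and $k=|A|$ is large, then
\begin{equation}\label{basic}
k^2\leq V_A\leq\tfrac43k^2,\qquad V_A\leq\mu_A(\sigma)\leq V_A+Ck^{4/3}\leq\tfrac32k^2 .
\end{equation}
To bound $V_A$ from above, take a boundary point with $|\xi_1|^2=|a|/k$ and $|\xi_2|^2=|b|/k$. To bound $\mu_A$ from above, use the test function $(1-k^{2/3}d)_+$, where $d$ is the distance to an orbit on which $W_A=V_A$. Near that orbit $|\nabla W_A|\leq Ck^2$.

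\begin{lem}\label{gaps}
For every $\sigma\in[0,\sigma_0]$ and every large $M$ there is a balanced weight $A$ with $M\leq\mu_A(\sigma)\leq M+CM^{1/4}$.
\end{lem}

\begin{proof}
Let $I_k$ be the set of integers in $[k/3,2k/3]$. Put $m_k(a)=\mu_{(a,k-a)}(\sigma)$ and $m_k^*=\min_{I_k}m_k$. For a balanced weight $(a,b)$ with positive entries and $a+b=k$,
$$W_{(a+1,b-1)}+W_{(a-1,b+1)}\leq(2+18k^{-2})W_{(a,b)} .$$
We use the minimiser for $(a,b)$ as a test function for its two neighbours. By \eqref{basic} this gives
\begin{equation}\label{concave}
m_k(a+1)-2m_k(a)+m_k(a-1)\leq27,\qquad a\in I_k .
\end{equation}
Increasing the smaller entry of a weight by one gives, in the same way, $m_{k+1}^*\leq m_k^*+Ck$. Take the largest $k$ with $m_k^*<M$. Then $k$ is large, $k^2<M$, and $M\leq m_k^*+Ck$.

Put $L=k^2/\sin^2(\beta+\sigma)$. By \eqref{basic}, $m_k^*\leq m_k(\lfloor k/2\rfloor)\leq L+Ck^{4/3}$. On the other hand $W_{(a,k-a)}\geq L$ on $\overline{\Omega^\sigma}$. Equality requires $|\xi_1|^2=a/k$, $|\xi_2|^2=1-a/k$ and, since $\eta>0$, also $|\xi_1|=|\xi_2|$. By compactness, at both ends of $I_k$ we therefore have $m_k\geq(1+c)L>M$.

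Starting from a minimum point of $m_k$, move to the right, and let $a_1$ be the first point with $m_k(a_1)\geq M$. Put $d_i=m_k(a_1-i)-m_k(a_1-i-1)$. By \eqref{concave}, $d_i\geq d_0-27i$ as long as we stay in $I_k$. Since $m_k>M$ at the left end, some $d_i$ is negative before that end is reached. Hence all indices with $27i<d_0$ stay within $I_k$, and
$$\sum_{i\geq1}(d_0-27i)_+\leq m_k(a_1-1)-m_k^*\leq Ck .$$
Thus $d_0\leq Ck^{1/2}$. As $M\leq m_k(a_1)<M+d_0$, the lemma follows.
\end{proof}

\subsection{Corrugated caps}
Fix a smooth invariant function $\chi$ on $\Sp^{n-2}$ with $0\leq\chi\leq1$, which equals $1$ where $\min(|\xi_1|,|\xi_2|)\geq1/6$ and vanishes near $\{\xi_1\xi_2=0\}$. For a balanced weight $A$ put
$$k=|A|,\qquad \Theta=A\cdot\theta,\qquad h=c_0k^{-2}.$$
When $\sigma+4h\leq\sigma_0$, define
$$\Omega^{\sigma,A}=\Omega\big(\psi_0+\sigma+h(2-\chi\cos2\Theta)\big).$$
The last term has $C^2$ norm $O(c_0)$, uniformly in $A$. So this is a cap if $c_0$ is small, and
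$$\Omega^\sigma\Subset\Omega^{\sigma,A}\Subset\Omega^{\sigma+4h}.$$

The cap $\Omega^{\sigma,A}$ is invariant under $G_A=\{\gamma\in\T^2:A\cdot\gamma\in\pi\Z\}$ and under the conjugation $\theta\mapsto-\theta$. We use two types.

The type $\delta_A$ is the real character by which $\cos\Theta$ transforms under $G_A$ and the conjugation. On $\Omega^\sigma$ the functions of this type are the sums $\sum F_j\cos j\Theta$, over odd $j\geq1$, with invariant $F_j$. Hence $\mu(\Omega^\sigma,\delta_A)=\mu_A(\sigma)$.

For $B\notin2\Z A$, the type $\delta_{A,B}$ is the real representation of $G_A$ determined by the characters $e^{\pm iB\cdot\gamma}$. On $\Omega^\sigma$ the functions of this type are those whose weights lie in $\pm B+2\Z A$. Hence
\begin{equation}\label{typeB}
\mu(\Omega^\sigma,\delta_{A,B})=\min_{j\in\Z}\mu_{B+2jA}(\sigma).
\end{equation}

On any of these caps, the fundamental theorem of calculus in $t$ gives
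\begin{equation}\label{trace}
\int_{\Sp^{n-2}}\ \sup_{1/2\leq t\leq\psi(\xi)}|w|^2\,d\xi\leq C\|w\|_2\,(\|w\|_2+\|\nabla w\|_2).
\end{equation}
We use this to bound integrals over the boundary and over thin layers. The next lemma is the main estimate of the paper.

\begin{lem}\label{gain}
There is $c_1>0$ such that, for balanced $A$ with $k=|A|$ large,
$$\mu(\Omega^{\sigma,A},\delta_A)\geq\mu_A(\sigma)+c_1k^{2/3}.$$
\end{lem}

\begin{proof}
Write $\Omega=\Omega^\sigma$, $\Omega'=\Omega^{\sigma,A}$, $W=W_A$, $\mu=\mu_A(\sigma)$ and $\mu'=\mu(\Omega',\delta_A)$. We may assume $\mu'\leq\mu+k$. Let $\phi$ be an eigenfunction of type $\delta_A$ on $\Omega'$, with eigenvalue $\mu'$ and norm one. As $\Omega'$ is convex, the Bochner--Reilly formula \cite{R} gives $\|\nabla^2\phi\|_2\leq\|\Delta\phi\|_2$. Thus
$$\|\nabla\phi\|_2\leq Ck,\qquad\|\nabla^2\phi\|_2\leq Ck^2 .$$

\textit{Step 1: Reduction to the boundary of $\Omega$.} Put $e=|\nabla\phi|^2-\mu\phi^2$ and $S=\Omega'\setminus\Omega$. Applying \eqref{trace} to $\phi$ and to $|\nabla\phi|$, we get
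\begin{equation}\label{layer}
\int_S|\nabla\phi|^2+k^2\phi^2\leq Chk^3\leq Ck .
\end{equation}
We have $\mu'-\mu=\int_\Omega e+\int_Se$. The restriction of $\phi$ to $\Omega$ is of type $\delta_A$, so $\int_\Omega e\geq0$. Consequently
\begin{equation}\label{excess}
0\leq\int_\Omega e\leq Ck,\qquad \mu'-\mu\geq\int_Se .
\end{equation}
Since $|\nabla e|\leq2|\nabla\phi|(|\nabla^2\phi|+\mu|\phi|)$, the bound \eqref{layer} gives $\int_S(|e|+|\nabla e|)\leq Ck^{5/2}$. In $\int_Se$ we may therefore replace the integrand, along each meridian, by its value on $\partial\Omega$. The error is $O(hk^{5/2})$, and so
\begin{equation}\label{boundary}
\int_Se=h\int_{\partial\Omega}(2-\chi\cos2\Theta)\,e\,d\varsigma+O(k^{1/2}),
\end{equation}
where $d\varsigma=\sin^{n-2}(\psi_0+\sigma)\,d\xi$. This measure is invariant under $\T^2$.

\textit{Step 2: The first harmonic.} On $\Omega$ write $\phi=\sqrt2F\cos\Theta+R$, where $F$ is invariant and $R$ contains the harmonics $\cos j\Theta$ with $j\geq3$. By orthogonality,
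$$\int_\Omega e=\int_\Omega\big(|\nabla F|^2+(W-\mu)F^2\big)+\int_\Omega\big(|\nabla R|^2-\mu R^2\big).$$
The first integral is nonnegative. Also $\int|\nabla R|^2\geq9k^2\int R^2$, while $\mu\leq\frac32k^2$. So \eqref{excess} gives
\begin{equation}\label{FR}
\int_\Omega|\nabla F|^2+(W-\mu)F^2\leq Ck,\qquad\int_\Omega|\nabla R|^2+k^2R^2\leq Ck .
\end{equation}
The first harmonic is a weighted average of rotations of $\phi$, so $\|\nabla^2R\|_2\leq Ck^2$. Hence, by \eqref{trace},
\begin{equation}\label{Rtrace}
\int_{\partial\Omega}(|\nabla R|^2+k^2R^2)\,d\varsigma\leq Ck^{5/2}.
\end{equation}

Since $\nabla F\perp\nabla\Theta$, we have the pointwise bound
$$e\geq2F^2\big(0.95\,W\sin^2\Theta-1.05\,\mu\cos^2\Theta\big)-C(|\nabla R|^2+k^2R^2).$$
We multiply by the positive factor $2-\chi\cos2\Theta$ and average over $\T^2$. The first term on the right becomes
$$F^2\big(0.95\,W(2+\chi/2)-1.05\,\mu(2-\chi/2)\big).$$
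This is at least $\frac12\mu F^2$. Indeed, where $\chi=1$ we use $W\geq0.95\,\mu$, which follows from \eqref{basic}. Where $\chi<1$ we have $W\geq4k^2\geq2\mu$. Together with \eqref{excess}, \eqref{boundary} and \eqref{Rtrace}, this yields
\begin{equation}\label{almost}
\mu'-\mu\geq\frac{c_0}2\int_{\partial\Omega}F^2\,d\varsigma-Ck^{1/2}.
\end{equation}

\textit{Step 3: $F$ is large on the boundary.} By \eqref{layer} and \eqref{FR}, $\int_\Omega F^2=1+O(1/k)$. By \eqref{basic}, $W-\mu\geq-Ck^{4/3}$. So \eqref{FR} implies
\begin{equation}\label{Fsize}
\int_\Omega|\nabla F|^2+|W-\mu|F^2\leq Ck^{4/3}.
\end{equation}
Let $s=k^{-5/6}$, and define $T(t,\xi)=((1-s)t,\xi)$. This map distorts the metric by a factor $1+O(s)$. Moreover $W\leq(1-cs)\,W\circ T$ on $\Omega$, because $t\cot t\geq c$ there.

Let $m=\int_{\Omega\setminus T\Omega}F^2$. By \eqref{trace} and \eqref{Fsize}, $m\leq Csk^{2/3}$, which is small. Integrating along meridians from the boundary, we also get
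$$m\leq Cs\int_{\partial\Omega}F^2\,d\varsigma+Cs^2k^{4/3}.$$
Now we use $F\circ T$ as a test function for $\mu$ and change variables. By \eqref{Fsize}, and then by \eqref{FR} and the lower bound for $W-\mu$,
\begin{align*}
0&\leq\int_{T\Omega}\big(|\nabla F|^2+(W-\mu)F^2\big)+Csk^{4/3}-csk^2\int_{T\Omega}F^2\\
&\leq Ck+Ck^{4/3}m-csk^2 .
\end{align*}
Since $sk^2=k^{7/6}$, $sk^{4/3}=k^{1/2}$ and $s^2k^{8/3}=k$, this reads
$$ck^{7/6}\leq Ck+Ck^{1/2}\int_{\partial\Omega}F^2\,d\varsigma .$$
Hence $\int_{\partial\Omega}F^2\,d\varsigma\geq ck^{2/3}$, and \eqref{almost} proves the lemma.
\end{proof}

In contrast, the corrugation cannot raise the other type by more than a constant.

\begin{lem}\label{other}
Let $A=(a,b)$ and $B=(a',b')$ be balanced, with $aa'>0$ and $bb'<0$. Put $\sigma'=\sigma+4h$. Suppose that $k=|A|$ is large and that $\mu_A(\sigma)\leq\mu_B(\sigma')\leq\mu_A(\sigma)+k$. Then
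$$\mu(\Omega^{\sigma'},\delta_{A,B})=\mu_B(\sigma'),\qquad\mu(\Omega^{\sigma,A},\delta_{A,B})\leq\mu_B(\sigma')+C .$$
\end{lem}

\begin{proof}
Write $\mu_B=\mu_B(\sigma')$. By \eqref{basic}, $\mu_B<2k^2$ and $k/2\leq|B|\leq3k/2$. As $B$ is balanced, $\big||a'|-|b'|\big|\leq k/2$. The assumption on the signs then gives
$$|B+2jA|\geq2|j|k-k/2\geq3k/2\qquad(j\neq0).$$
So $\mu_{B+2jA}(\sigma')>2k^2$ for $j\neq0$, and the first assertion follows from \eqref{typeB}.

Let $F$ be the normalised minimiser for $\mu_B$ on $\Omega^{\sigma'}$. By \eqref{basic}, $\|\nabla F\|_2\leq Ck^{2/3}$ and $W_B-\mu_B\geq-Ck^{4/3}$. Put $S=\Omega^{\sigma'}\setminus\Omega^{\sigma,A}$. By \eqref{trace}, $\int_SF^2\leq Chk^{2/3}\leq Ck^{-4/3}$. Therefore $\phi=Fe^{iB\cdot\theta}$ satisfies
$$\int_{\Omega^{\sigma,A}}|\nabla\phi|^2-\mu_B|\phi|^2=-\int_S\big(|\nabla F|^2+(W_B-\mu_B)F^2\big)\leq C .$$
The real and imaginary parts of $\phi$ are of type $\delta_{A,B}$, and $\int_{\Omega^{\sigma,A}}|\phi|^2\geq1/2$. This gives the second assertion.
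\end{proof}

\subsection{Proof of Proposition \ref{chain}}
Start with $\sigma$ and a large balanced weight $A$. Put $\mu=\mu_A(\sigma)$ and $\sigma'=\sigma+4h$. Since $k^{1/2}=o(k^{2/3})$, Lemma \ref{gaps} provides balanced weights $A'$ and $B$ with
$$\mu+\tfrac14c_1k^{2/3}\leq\mu_{A'}(\sigma')<\mu_B(\sigma')\leq\mu+\tfrac34c_1k^{2/3}.$$
We choose the signs of $B$ as in Lemma \ref{other}. By Lemmas \ref{gain} and \ref{other}, the three consecutive pairs
$$(\Omega^\sigma,\delta_A),\qquad(\Omega^{\sigma,A},\delta_{A,B}),\qquad(\Omega^{\sigma'},\delta_{A'})$$
satisfy (1) and (2). We now repeat the cycle with $(\sigma',A')$ in place of $(\sigma,A)$.

In one cycle the level $\mu$ is replaced by $\mu^+=\mu_{A'}(\sigma')$, where $c\mu^{1/3}\leq\mu^+-\mu\leq C\mu^{1/3}$. Hence
$$\sigma'-\sigma\leq C\mu^{-1}\leq C\big(\mu^{-1/3}-(\mu^+)^{-1/3}\big).$$
The right side telescopes. So if we start with $\sigma=0$ and any sufficiently large balanced weight, then $\sigma+4h$ never exceeds $\sigma_0$. The cycle can be repeated indefinitely, and the weights tend to infinity.

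It remains to exhaust the hemisphere. Take $\beta_i\uparrow\pi/2$. Choose the corresponding $\eta$ and $\sigma_0$ so small that every cap of the $i$-th family is compactly contained in every cap of the next. Run the cycle in the $i$-th family until the weight $A$ is large enough to start the next family. After the pair $(\Omega^\sigma,\delta_A)$, pass directly to the corrugated cap $\Omega^{0,A}$ of the next family, and continue there. This preserves (1) and (2).

For (3), note that rescaling $t$ along meridians maps each cap equivariantly onto $\{t<1\}$, with a bi-Lipschitz constant that depends only on $n$. All weights occurring in $\delta_A$ or $\delta_{A,B}$ have size at least $|A|/2$. So $\mu(\Omega_j,\delta_j)\geq c(n)|A|^2$ for the current weight $A$, and this tends to infinity. \qed

\section{Failure of Chernoff's theorem on convex domains and their doubles}

\subsection{Passing from one cone to the next}
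Let $D\subset\R^n$ be a bounded convex domain, and let $u\neq0$ be a Neumann eigenfunction of $D$ with eigenvalue $\lambda>0$. We call $(D,u)$ \emph{admissible}, with vertex $o$ and cap $\Omega$, if
\begin{enumerate}
\item[(i)] $D$ coincides with $o+C(\Omega)$ near $o$, and $\partial D\setminus\{o\}$ is smooth;
\item[(ii)] the maximum of $|u|$ over $\partial D$ is attained only at strictly convex points.
\end{enumerate}
We extend $u$ by zero outside $D$ and put
$$K_m(D,u)=\sup_{r>0}\,r^{-m}\|u\|_{L^2(B(o,r))}.$$
By \eqref{decay}, this is finite if $m$ does not exceed the exponent of the leading term of $u$ at $o$.

\begin{prop}\label{glue}
Let $\Omega\Subset\Omega'$ be $\delta$-symmetric caps. Let $(D,u)$ be admissible with vertex $o$ and cap $\Omega$, and suppose that its leading term $\phi$ is of type $\delta$. Let $\phi'$ be any Neumann eigenfunction of $\Omega'$ with eigenvalue less than $\mu(\Omega',\delta)$. Denote the exponents of $\phi$ and $\phi'$ by $\alpha$ and $\alpha'$.

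Then for all small $\eps>0$ there is an admissible pair $(D_\eps,u_\eps)$, with the same eigenvalue and with cap $\Omega'$, whose leading term is a nonzero multiple of $\phi'$. Moreover, as $\eps\to0$:
\begin{enumerate}
\item $D_\eps$ is obtained from $D$ by a change inside $B(o,C\eps)$, and by deforming a compact set of strictly convex boundary points by a map that tends to the identity in $C^\infty$;
\item $u_\eps\to u$ in $L^2(\R^n)$;
\item $\limsup K_m(D_\eps,u_\eps)\leq K_m(D,u)$ for $0\leq m\leq\min(\alpha,\alpha')$.
\end{enumerate}
\end{prop}

No symmetry is assumed for $D$ or for $u$. In the proof the constants may depend on all the data, but not on $\eps$.

\begin{proof}
We take $o=0$. Since $\phi$ is of type $\delta$, it is not constant, and $\alpha>0$.

\textit{Step 1: A model domain.} Let $N$ and $N'$ be the functions defining $C(\Omega)$ and $C(\Omega')$. Then $N>N'$ away from $0$. Let $\zeta$ be a smooth convex function on $[0,\infty)$, constant near $0$, with $\zeta(s)=s$ for large $s$. Put
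$$\Phi=N'+\zeta(N-N'),\qquad\mathcal N=\{x_n>\Phi(x')\}.$$
We have $0\leq\zeta'\leq1$ and
$$\nabla^2\Phi=(1-\zeta')\nabla^2N'+\zeta'\nabla^2N+\zeta''\,\nabla(N-N')\otimes\nabla(N-N').$$
So $\mathcal N$ is convex, and its boundary is strictly convex where $\zeta''>0$. The domain $\mathcal N$ is $\delta$-symmetric and is contained in $C(\Omega)$. It coincides with $C(\Omega)$ outside a ball, and with $o'+C(\Omega')$ in a ball $B(o',2r_1)$, where $o'=(0,\zeta(0))$.

Let $\mathcal H$ be the Hilbert space of functions $w\in L^{2n/(n-2)}(\mathcal N)$ with $\nabla w\in L^2$, normed by $\|\nabla w\|_2$. Put $U(r\omega)=r^\alpha\phi(\omega)$. By the Lax--Milgram lemma there is a unique Neumann harmonic function $v$ on $\mathcal N$ with $v-U\in\mathcal H$. By uniqueness, $v$ is of type $\delta$.

Let $E$ be the span of the Neumann eigenfunctions of $\Omega'$ with exponent at most $\alpha'$. Let $\Psi(v)$ be the orthogonal projection onto $E$ of the function $\omega\mapsto v(o'+r_1\omega)$. By the hypothesis on $\phi'$, the space $E$ is orthogonal to all functions of type $\delta$. Hence
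\begin{equation}\label{zero}
\Psi(v)=0 .
\end{equation}

\textit{Step 2: Control of the low modes.} Let $Y$ be a smooth compactly supported vector field, supported near the part of $\partial\mathcal N$ far from the origin. We solve the problem of Step 1 on $(\id+sY)\mathcal N$ and pull the solution back to $\mathcal N$. This gives a function $v_s$ that depends smoothly on $s$. We claim that the linear map $Y\mapsto\frac d{ds}\big|_{s=0}\Psi(v_s)$ is onto $E$.

Suppose that $g\in E$ is orthogonal to its range. Define $z\in\mathcal H$ by
$$\int_{\mathcal N}\nabla z\cdot\nabla w=\int_{\Omega'}w(o'+r_1\omega)\,g(\omega)\,d\omega,\qquad w\in\mathcal H .$$
We differentiate the equation for $v_s$, test it with $z$, and use \eqref{hadamard} with $\lambda=0$. This gives $\int_{\partial\mathcal N}(Y\cdot\nu)\,\nabla v\cdot\nabla z=0$ for all $Y$. So $\nabla v\cdot\nabla z=0$ on the far part of $\partial\mathcal N$.

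Assume that $z$ does not vanish identically near infinity. Let $r^{-\gamma}\phi_1(\omega)$ be the first term of its expansion there, so that $\gamma\geq n-2$. The leading term of $\nabla v\cdot\nabla z$ then gives
$$\nabla\phi\cdot\nabla\phi_1=\alpha\gamma\,\phi\phi_1\quad\text{on }\partial\Omega .$$
Lemma \ref{flow} shows that $\phi_1=0$, a contradiction. Thus $z$ vanishes near infinity, and by analyticity it vanishes outside $B(o',r_1)$. Taking $w=z$ in its definition, we get $z=0$. So $g=0$, and the claim is proved.

We can therefore choose fields $Y_p$, depending linearly on $p\in E$, with the following property. If $v_p$ is the solution for $\mathcal N_p=(\id+Y_p)\mathcal N$, then $p\mapsto\Psi(v_p)$ has an invertible derivative at $p=0$.

We still need $\mathcal N_p$ to be convex. Let $\zeta_1$ be a function of the same kind as $\zeta$, equal to $\zeta$ near $0$, with $\zeta_1''(N-N')>0$ on the supports of the $Y_p$. Replace $\zeta$ by $(1-\tau)\zeta+\tau\zeta_1$, with $\tau>0$ small. This changes $\Phi$ little in the Lipschitz norm, so the derivative remains invertible. The identity \eqref{zero} remains true by symmetry. Now $\partial\mathcal N$ is strictly convex on the supports of the $Y_p$, so $\mathcal N_p$ is convex for small $p$.

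By the inverse function theorem there are a small $p_*$ and a number $b\neq0$ such that
\begin{equation}\label{target}
\Psi(v_{p_*})=b\phi',\qquad\text{and } p\mapsto\Psi(v_p)\text{ has an invertible derivative at }p_* .
\end{equation}
Let $\Xi_p:C(\Omega)\to\mathcal N_p$ be a fixed vertical bi-Lipschitz map onto $\mathcal N$, followed by $\id+Y_p$. We take it to be the identity outside a fixed ball $B(0,R)$.

\textit{Step 3: Control of the eigenvalue.} Let $\mathcal V$ be the Neumann eigenspace of $D$ for $\lambda$, and let $P$ be the orthogonal projection of $L^2(D)$ onto it. Consider smooth compactly supported fields $Z$ whose supports meet $\partial D$ only in strictly convex points. Define $Q(Z)\in\mathcal V$ by
$$(Q(Z),z)=-\int_{\partial D}(Z\cdot\nu)(\nabla u\cdot\nabla z-\lambda uz),\qquad z\in\mathcal V .$$
By (ii) and Lemma \ref{flow}, $Q$ is onto. So we can choose fields $Z_q$, depending linearly on $q\in\mathcal V$, with $Q(Z_q)=q$.

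\textit{Step 4: Insertion of the model.} Put $\kappa=\eps^{\alpha+(n-2)/2}$. Let $(p,q)$ range over a small closed ball around $(p_*,0)$. Define a map $\Xi$ on $D$ by
$$\Xi(x)=\eps\,\Xi_p(x/\eps)\quad\text{in }B(0,R\eps),\qquad\Xi(x)=x+\kappa Z_q(x)\quad\text{elsewhere}.$$
For small $\eps$ the domain $\Xi(D)$ is locally convex, hence convex. It satisfies (i) with vertex $\eps o'$ and cap $\Omega'$. The maps $\Xi$ are uniformly bi-Lipschitz, and their derivatives tend to the identity almost everywhere as $\eps\to0$.

For small $\eps$ the symmetric forms $a_\Xi(w,\cdot)+(Pw,\cdot)$ define isomorphisms from $H^1(D)$ to its dual, with uniformly bounded inverses. Otherwise, along some sequence $\eps_i\to0$, there would be unit vectors $w_i\in H^1(D)$ whose images tend to zero. A weak limit $w$ would satisfy $a_{\id}(w,\cdot)+(Pw,\cdot)=0$, so $w=0$. Then $w_i\to0$ in $L^2$, and testing with $w_i$ gives $\nabla w_i\to0$, a contradiction.

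We may thus define $w\in H^1(D)$, depending continuously on $(p,q)$, by
\begin{equation}\label{corrector}
a_\Xi(u+w,\cdot)+(Pw,\cdot)=0 .
\end{equation}
By \eqref{blowup}, the $H^1$ norm of $u$ on $D\cap B(0,R\eps)$ is $O(\kappa)$. So the functional $a_\Xi(u,\cdot)=(a_\Xi-a_{\id})(u,\cdot)$ has norm $O(\kappa)$, and
\begin{equation}\label{wsmall}
\|w\|_{H^1(D)}\leq C\kappa .
\end{equation}

We compute two limits. For $z\in\mathcal V$, equation \eqref{corrector} gives
$$(Pw,z)=-(a_\Xi-a_{\id})(u+w,z).$$
The contribution of $B(0,R\eps)$ is $o(\kappa)$, because the $H^1$ norm of $z$ on that ball tends to zero. By \eqref{hadamard} and \eqref{wsmall}, the remaining contribution is $\kappa(q,z)+O(\kappa^2)$. Hence, uniformly in $(p,q)$,
\begin{equation}\label{limit1}
\kappa^{-1}Pw\longrightarrow q .
\end{equation}

Next, by \eqref{wsmall} and Sobolev's inequality, the functions $\eps^{-\alpha}w(\eps x)$ are bounded in $L^{2n/(n-2)}$, and their gradients are bounded in $L^2$. Let $\eps\to0$ along a sequence on which $(p,q)$ converges, and let $w_*$ be a weak limit of these functions. We rescale \eqref{corrector} and test it with functions of bounded support. The terms containing $\lambda$ and $P$ disappear in the limit. By \eqref{blowup}, $(U+w_*)\circ\Xi_p^{-1}$ is Neumann harmonic on $\mathcal N_p$. By uniqueness it is the solution constructed in Step 2.

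Write $\tilde u=(u+w)\circ\Xi^{-1}$. Since the sequence was arbitrary, we conclude that, uniformly in $(p,q)$,
\begin{equation}\label{limit2}
\Psi\big(\eps^{-\alpha}\tilde u(\eps\,\cdot)\big)\longrightarrow\Psi(v_p).
\end{equation}

By \eqref{target}, the map $(p,q)\mapsto(\Psi(v_p)-b\phi',\,q)$ has a nondegenerate zero at $(p_*,0)$. By \eqref{limit1}, \eqref{limit2} and the stability of the Brouwer degree, for every small $\eps$ there is $(p,q)$ with
$$Pw=0,\qquad\Psi\big(\eps^{-\alpha}\tilde u(\eps\,\cdot)\big)=b\phi' .$$
For this choice put $D_\eps=\Xi(D)$ and $u_\eps=\tilde u$. The first equation and \eqref{corrector} show that $u_\eps$ is a Neumann eigenfunction of $D_\eps$ with eigenvalue $\lambda$. The second equation and \eqref{expansion} show that its leading term is a nonzero multiple of $\phi'$.

\textit{Step 5: The estimates.} Assertion (1) is clear, and (2) follows from \eqref{wsmall}. The uniform H\"older estimate shows that $u_\eps\circ\Xi\to u$ uniformly. So (ii) holds for small $\eps$, and $(D_\eps,u_\eps)$ is admissible.

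Let $\bar\alpha=\min(\alpha,\alpha')$. For $\eps r_1\leq r\leq1$, we use \eqref{decay}, \eqref{wsmall} and the inequalities of H\"older and Sobolev to get
$$\|u_\eps\|_{L^2(B(\eps o',r))}\leq C(r^{\alpha+n/2}+r\kappa)\leq Cr^{\bar\alpha+n/2}.$$
The function $\omega\mapsto u_\eps(\eps o'+\eps r_1\omega)$ has norm $O(\eps^\alpha)$ in $L^2(\Omega')$. So for $r\leq\eps r_1$, applying \eqref{decay} to $u_\eps$ gives
$$\|u_\eps\|_{L^2(B(\eps o',r))}\leq Cr^{n/2}\eps^\alpha(r/\eps)^{\alpha'}\leq Cr^{\bar\alpha+n/2}.$$
For $m\leq\bar\alpha$, the radii $r\leq r_0$ therefore contribute at most $Cr_0^{n/2}$ to the supremum that defines $K_m(D_\eps,u_\eps)$. For $r\geq r_0$ the quantities in that supremum converge uniformly, by (2). Letting $r_0\to0$ proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{convex}}
Let $\Omega_j$ and $\delta_j$ be as in Proposition \ref{chain}.

\textit{Step 1: The first pair.} Round off the edge of the truncated cone $C(\Omega_0)\cap\{x_n<1\}$. This gives a bounded convex $\delta_0$-symmetric domain $D^0$ satisfying (i). Write $D^0=\{\mathcal G<1\}$, where $\mathcal G$ is its Minkowski functional about an interior point of the axis. Put
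$$D^\tau=\{x:\mathcal G(x)+\rho_\tau(|x|^2)<1\}.$$
Here $\rho_\tau\geq0$ is smooth and convex, vanishes exactly on $[0,\tau]$, and tends to zero in $C^\infty$ on bounded sets as $\tau\to0$. For small $\tau$ the domain $D^\tau$ is convex and $\delta_0$-symmetric, and satisfies (i). Its boundary is strictly convex where $|x|^2>\tau$.

Let $u^\tau$ be a normalised lowest Neumann eigenfunction of type $\delta_0$ on $D^\tau$. Transfer it to $D^0$ by the radial map about the interior point. By the H\"older estimate, a subsequence converges uniformly to a nonzero Neumann eigenfunction of $D^0$ of type $\delta_0$. The limit vanishes at the vertex, but not on all of $\partial D^0$. So $(D^\tau,u^\tau)$ satisfies (ii) for some small $\tau$.

Call this pair $(D_0,u_0)$ and its eigenvalue $\lambda$. It is admissible with cap $\Omega_0$, and its leading term $\phi_0$ is of type $\delta_0$.

\textit{Step 2: The induction.} For $j\geq1$ let $\phi_j$ be an eigenfunction of type $\delta_j$ on $\Omega_j$ with eigenvalue $\mu(\Omega_j,\delta_j)$. Let $\alpha_j$ be the exponent of $\phi_j$, so that $\alpha_j\to\infty$. By (1) and (2) of Proposition \ref{chain}, we can apply Proposition \ref{glue} repeatedly. We obtain admissible pairs $(D_j,u_j)$ with eigenvalue $\lambda$, cap $\Omega_j$, vertex $o_j$, and leading term a multiple of $\phi_j$.

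Let $r_j\leq2^{-j}$ be a radius within which $D_j$ coincides with $o_j+C(\Omega_j)$. At each stage we take $\eps$ so small that the following hold.
\begin{enumerate}
\item[(a)] $\|u_{j+1}-u_j\|_2\leq2^{-j-2}\|u_0\|_2$.
\item[(b)] $K_m(D_{j+1},u_{j+1})\leq K_m(D_j,u_j)+2^{-j}$ for all integers $0\leq m\leq\min(\alpha_j,\alpha_{j+1})$.
\item[(c)] All changes near the vertex after stage $j$ take place in $B(o_j,r_j/(j+4))$.
\item[(d)] The boundaries converge in $C^\infty$ away from $o=\lim o_j$.
\end{enumerate}

\textit{Step 3: The limit.} The domains $D_j$ converge to a bounded convex domain $D$, whose boundary is smooth away from $o$. The conical parts of the boundaries are not strictly convex, so the deformations by the fields $Z_q$ never touch them. By (c), $\partial D$ therefore contains $o_j+\frac12r_j\,\partial\Omega_j$ for every $j$.

Now $|o-o_j|/r_j\to0$, and $\partial\Omega_j$ tends to the equator. Hence the only supporting hyperplane of $D$ at $o$ is the horizontal one. A convex domain with a unique supporting hyperplane at every boundary point has $C^1$ boundary.

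By (a), $u_j\to u\neq0$ in $L^2(\R^n)$. The fields $1_{D_j}\nabla u_j$ are bounded in $L^2$, and they converge weakly to $1_D\nabla u$. So the identity
$$\int_{D_j}\nabla u_j\cdot\nabla\varphi=\lambda\int_{D_j}u_j\varphi,\qquad\varphi\in C^\infty(\R^n),$$
passes to the limit. Thus $u$ is a Neumann eigenfunction of $D$.

Fix an integer $m$. For all large $j$ we have $\alpha_j\geq m$, so by (b) the numbers $K_m(D_j,u_j)$ are eventually bounded. Therefore $\|u\|_{L^2(B(o,r))}\leq C_mr^m$ for all $r>0$. Moser's estimate gives, for small $r$,
$$\sup_{D\cap B(o,r)}|u|\leq Cr^{-n/2}\|u\|_{L^2(B(o,2r))}\leq C_m'r^{m-n/2}.$$
As $m$ is arbitrary and $u$ is bounded, the theorem follows. \qed

\subsection{Proofs of Theorem \ref{alex} and Corollary \ref{smooth}}
Let $X$ be the double of $\overline D$, that is, two copies of $\overline D$ glued along $\partial D$, with the length metric. It is homeomorphic to $\Sp^n$. Since $\partial D$ is $C^1$, every tangent cone of $X$ is $\R^n$.

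Consider the boundary of the $\eps$-neighbourhood of $\overline D\times\{0\}$ in $\R^{n+1}$. It consists of two copies of $\overline D$ joined by a strip of width $\pi\eps$, and it converges to $X$ as $\eps\to0$. We approximate these convex hypersurfaces by smooth ones with positive definite second fundamental form. This gives closed manifolds $M_i$ of positive sectional curvature which converge to $X$, with volumes tending to $2|D|$. In particular $X$ is an Alexandrov space of nonnegative curvature. This proves (1).

Let $f$ equal $u$ on both copies of $\overline D$. The Dirichlet form of $X$ is the sum of the Dirichlet integrals over the two copies, and the restriction of a test function to either copy lies in $H^1(D)$. Hence $-\Delta f=\lambda f$ on $X$. The function $f$ vanishes to infinite order at $o$. Also $\|\Delta^mf\|_2=\lambda^m\|f\|_2$, so \eqref{carleman} holds. This proves (2). For (3), take the function $f(x)e^{\sqrt\lambda s}$ on $X\times\R$. \qed

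\medskip

Finally, let $\Lambda=\lambda+1$. By the theorem of Cheeger and Colding \cite{CC}, the eigenvalues of $M_i$ converge to those of $X$, with multiplicity. Along a subsequence, orthonormal bases of eigenfunctions converge, term by term and uniformly, to such a basis on $X$. So $f$ is a uniform limit of linear combinations $f_i$ of eigenfunctions on $M_i$ with eigenvalues at most $\Lambda$.

Suppose that the estimate in Corollary \ref{smooth} held. We apply it to $f_i$ at points converging to $o$ and pass to the limit. This gives $\|f\|_{L^2(B(o,r))}\geq cr^N\|f\|_2$ for $0<r<1$, which contradicts the vanishing of $f$ to infinite order. \qed

\end{document}
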